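\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop-defi}[thm]{Proposition-Definition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\mM}{\mathcal M}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\git}{/\!\!/}
\newcommand{\pH}{{}^p\mathcal H}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\title{Real Generalized Donaldson-Thomas Invariants}
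\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct generalized Donaldson-Thomas invariants of Calabi-Yau threefolds defined over the real numbers.
Let $M$ be a moduli space of Gieseker semistable sheaves on such a threefold.

We attach an integer weight to every real point of $M$, strictly semistable points included. We show that the weights can be oriented and that their total is invariant under real deformations. The invariants satisfy a wall-crossing formula, which is a form of the Kontsevich-Soibelman formula at $q=-1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background, history and results}
Thomas \cite{Tho} defined Donaldson-Thomas (DT) invariants as virtual counts of stable sheaves on a complex Calabi-Yau threefold. Joyce-Song \cite{JS} and Kontsevich-Soibelman \cite{KoSo} extended the theory to strictly semistable sheaves and found its wall-crossing formula. The underlying integers, called BPS invariants, are Euler characteristics of perverse sheaves on the coarse moduli spaces \cite{MR,DM,BDIKP}. Joyce and Song prove deformation invariance by way of stable pairs. Kiem, Li and Savvas \cite{KLS} observed that this argument is hard to carry to other settings, and gave a direct construction of deformation invariant counts by Kirwan blowups.

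This paper treats threefolds defined over $\bR$, where one wants a signed count of semistable sheaves in the spirit of Welschinger's count of real curves \cite{Wel}. There are three new difficulties.

First, signs require an orientation. Second, a real stable sheaf can pass through a strictly semistable one and come out quaternionic (Example~\ref{ex:quat}), so sheaves defined over $\bR$ cannot be counted on their own. Third, stable pairs do not see the answer. The pairs on a stable sheaf form a projective space, whose real locus has Euler characteristic zero in odd dimension. The dimension is always odd when the class of the sheaf is divisible by two.

Let $W$ be a real Calabi-Yau threefold with a real polarization and a real volume form. Let $M$ be the projective moduli space of Gieseker semistable sheaves with a given Hilbert polynomial. The points of $M(\bR)$ are the polystable sheaves isomorphic to their complex conjugates.

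\begin{thm}[Sections~\ref{sec:inv} and \ref{sec:def}]\label{thm:A}
The space $M(\bR)$ carries a canonical local system $\fo$ with fibre $\bZ$ and a canonical constructible function $b$ with values in $\fo$. Let $W_t$ be a real algebraic family of polarized Calabi-Yau threefolds, with $t$ in an interval.
\begin{enumerate}
\item The local system $\fo$ is trivial on the total space $\bigcup_tM_t(\bR)$.
\item For every trivialization, the integer
$$\Omega^{\bR}(W_t)=\int_{M_t(\bR)}b\,d\chi$$
is independent of $t$.
\item A rigid stable sheaf in $M(\bR)$ has weight $\pm1$. The integer $\Omega^\bR$ is congruent modulo $2$ to the corresponding complex invariant $\Omega$.
\end{enumerate}
\end{thm}

We call $\Omega^\bR$ the real BPS invariant. There is no restriction on the rank, the polarization or the topology of $W(\bR)$.

Our second result describes a change of stability. The real invariants mix with the complex ones. The formula uses variables $x_a$ indexed by components of real moduli spaces, and variables $N_c$ indexed by components of complex moduli spaces. Variables of classes $\gamma$ and $\delta$ commute up to the factor $(-e^{-2\hbar})^{\chi(\gamma,\delta)}$.

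\begin{thm}[Theorem~\ref{thm:wc}]\label{thm:B}
Let $\mu$ be a generic real slope function on the category of Gieseker semistable sheaves with a fixed reduced Hilbert polynomial. The product, in order of decreasing slope $s$, of the elements
$$\exp\Big(\frac1{8\hbar}\sum_{\mu(c)=s}\Omega^\mu_c\,\mathrm{Li}_2(N_c)-\frac12\sum_{\mu(a)=s}\Omega^{\bR,\mu}_a\,\mathrm{artanh}(x_a)\Big)$$
has a logarithm which, modulo $\hbar$, is independent of $\mu$.
\end{thm}

\subsection{Sketch of the construction}
Near a real point, $M$ is the quotient of the critical locus of a real invariant function $f$ on a quiver representation space. The BPS sheaf is a sheaf of vanishing cycles of $f$. We let $b$ be the trace of complex conjugation on its stalks. This trace depends on the chart through a sign, and the signs define $\fo$.

The monodromy of $\fo$ around a loop turns out to be a square in the mod $2$ cohomology of the product of a circle and a closed $7$-manifold. It therefore vanishes.

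Deformation invariance is the main step. It cannot be checked point by point, because $b$ does not commute with specialization. A circle of critical points, for instance, can disappear. The local potentials $F_t$ also do not glue. We perturb each of them to $F_t+\hbar\rho$, where $\rho$ is a general linear function on the real moduli space. A symplectic dimension estimate shows that the perturbed critical points stay close to a single graph in $M_0(\bR)$, whatever the chart. We cut this graph at finitely many points and show that the flux of critical points through each cut does not depend on the chart.

\subsection{Further work and related results}
Real DT invariants of toric threefolds have been studied in physics, for example in \cite{Kre}. Levine \cite{Lev} constructed quadratically enriched virtual classes for oriented perfect obstruction theories, and these give real counts for fine moduli spaces. Bu \cite{Bu} counts semistable objects fixed by a holomorphic duality, which is a different problem.

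Several ideas below come from elsewhere. Behrend \cite{Beh} related virtual counts to characteristic cycles. Lemma~\ref{lem:limit} is a real version of a formula of Ginsburg \cite{Gin}. The role of periods in the exactness of relative shifted symplectic forms is explained by Park \cite{Par}. Orientation problems in DT theory were treated by index theory and parity in \cite{NO,JU}. Counting two real forms together, so that wall-crossings cancel, is the idea of Dunfield-Rasmussen \cite{DR} for Casson-Lin invariants. For quantum dilogarithm identities at roots of unity, see \cite{IY}.

This paper opens a new case of the theory and does not settle any of the standing conjectures of the complex case. In particular it does not address the comparison problem posed in \cite{KLS}. Theorem~\ref{thm:B} needs generic real slope functions. These exist when conjugation acts trivially on the N\'eron-Severi group, but they may fail to exist otherwise.

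\subsection{Outline of the paper}
Section~\ref{sec:van} collects facts on real vanishing cycles. Section~\ref{sec:chart} constructs real critical charts in families. In Section~\ref{sec:inv} we define the invariants and prove orientability. Section~\ref{sec:def} proves deformation invariance, and Section~\ref{sec:wc} proves the wall-crossing formula.

\subsection{Notation and conventions}
\begin{itemize}
\item[--] A real Calabi-Yau threefold is a smooth, projective, geometrically connected threefold $W$ over $\bR$ with $H^1(\mathcal O_W)=0$, together with a trivialization $\kappa$ of $K_W$ over $\bR$.
\item[--] Complex conjugation is denoted by $\sigma$ on every space, and $\sigma E$ is the conjugate of a sheaf $E$. A holomorphic function $h$ is real if $h\circ\sigma=\bar h$.
\item[--] Constructible functions on real spaces are subanalytically constructible. Integration uses the compactly supported Euler characteristic.
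\item[--] Neighbourhoods are analytic. Invariant neighbourhoods are saturated for the quotient map.
\item[--] We put $\langle E,F\rangle=\dim\Hom(E,F)-\dim\Ext^1(E,F)$. Thus $\chi(E,F)=\langle E,F\rangle-\langle F,E\rangle$.
\end{itemize}

\section{Real Vanishing Cycles}\label{sec:van}

In this section we recall the calculus of constructible functions and apply it to quotients of quiver representation spaces.

\subsection{Constructible functions}
Let $\alpha$ be a constructible function and $h$ a real analytic function on an open subset of $\bR^m$. We put
$$\varphi_h(\alpha)(y)=\alpha(y)-\int_{B\cap\{h=h(y)+\delta\}}\alpha\,d\chi,$$
where $B$ is a small closed ball around $y$ and $\delta>0$ is much smaller than its radius. For a holomorphic $h$ and a complex $\mathcal K$, we let $\varphi_h\mathcal K$ be $R\Gamma_{\{\re(h-c)\le0\}}\mathcal K$ along each fibre $h=c$. This functor is exact for the perverse t-structure.

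If $\sigma$ acts on $\mathcal K$, we write $\tr\mathcal K$ for the function on real points given by the alternating trace of $\sigma$ on stalks. We use the following standard facts.

\begin{itemize}
\item[(V1)] The operator $\varphi_h$ commutes with proper pushforward.
\item[(V2)] If $h$ is real and holomorphic, then $\tr\varphi_h\mathcal K=\varphi_h(\tr\mathcal K)$. This is the Lefschetz formula for $\sigma$ on the Milnor fibre.
\item[(V3)] The characteristic cycle $\CC$ is a bijection from constructible functions to conic subanalytic Lagrangian cycles \cite[Chapter IX]{KaSc}. Suppose that the graph of $dh$ meets the support of $\CC(\alpha)$ in a compact set over an open set $O$. Then their intersection number there is $\int_O\varphi_h(\alpha)\,d\chi$ \cite{Sch}. If $\alpha$ has compact support, the total intersection number is $\int\alpha\,d\chi$.
\end{itemize}
We fix the sign conventions for $\CC$ so that (V3) holds as stated.

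\begin{lem}\label{lem:limit}
As $\hbar\to0^+$, the translate of $\CC(\alpha)$ by $-df/\hbar$ tends to $\CC(\varphi_f(\alpha))$.
\end{lem}

\begin{proof}
The limit exists and is a subanalytic Lagrangian cycle \cite[\S3]{SV}. It is conic, because dilating the fibres only rescales $\hbar$. So it equals $\CC(\alpha')$ for some $\alpha'$.

Fix $y_0$, and assume $f(y_0)=0$. Put $r=|y-y_0|^2$ and $h=f-\hbar r$. Take a small closed ball $B$ around $y_0$, then a small $\delta>0$, and then $\hbar\ll\delta$. Since $\varphi_{-r}(\alpha')(y_0)=\alpha'(y_0)$, fact (V3) gives
$$\alpha'(y_0)=\int_{B\setminus\partial B}\varphi_h(\alpha)\,d\chi,$$
and the integrand is supported near $y_0$.

We claim that $\varphi_h(\alpha1_B)$ vanishes on $\partial B\cap\{|h|\le\delta\}$. Fix a Whitney stratification adapted to $\alpha$. Suppose that $h$ is critical on $S\cap\partial B$ at a point of this set, where $S$ is a stratum. Then so is $f$, and hence $f=0$ there. As $B$ is small, curve selection gives $df|_S=0$ at the point. So $dh|_S=-\hbar\,dr|_S$, and $h$ increases along a stratified vector field pointing into $B$. This proves the claim.

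Pushing forward by $h$, we obtain
$$\alpha'(y_0)=\int_{B\cap\{|h|\le\delta\}}\alpha\,d\chi-\int_{B\cap\{h=\delta\}}\alpha\,d\chi.$$
The values $\pm\delta$ are regular for $f$, so we may replace $h$ by $f$. The right side is then $\varphi_f(\alpha)(y_0)$.
\end{proof}

Since $\CC$ is multiplicative, the lemma gives the Thom-Sebastiani formula
\begin{equation}\label{eq:TS}
\varphi_{f_1+f_2}(\alpha_1\boxtimes\alpha_2)=\varphi_{f_1}(\alpha_1)\boxtimes\varphi_{f_2}(\alpha_2).
\end{equation}

\subsection{Real quiver models}
\begin{defi}
Let $H=\prod GL_{d_i}$ act on a representation space of a quiver. Let $\hat H$ contain $H$ with index two and extend the action, with the elements outside $H$ acting antilinearly. A \emph{real model} is an $\hat H$-invariant neighbourhood $U$ of the origin.
\end{defi}

The group $\hat H/H$ gives a real structure on $\pi\colon[U/H]\to U\git H$. We put
$$\mathcal P_U=\pH^1\big(\pi_*\bQ[\dim U-\dim H]\big),\qquad Y=(U\git H)(\bR),\qquad\alpha_U=\tr\mathcal P_U.$$
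On the locus of simple representations, $\mathcal P_U$ is the constant perverse sheaf. We embed $Y$ in some $\bR^m$ by real generators of the ring of invariants.

In any bounded range of degrees, $\pi_*$ is computed by a moduli space of framed representations. This space is smooth over $[U/H]$ and proper over $U\git H$. Hence $\pi_*$ commutes with $\varphi_h$ for every invariant holomorphic $h$ \cite[\S4]{DM}.

Let $V$ be a representation of $\hat H$ of the same kind, with a nondegenerate invariant real quadratic form $q$. Choose a maximal subspace $V^{>0}$ on which $\re q$ is positive, stable under a maximal compact subgroup of $\hat H$. Let $\epsilon(V)$ be the determinant on $V^{>0}$ of an antilinear element of that subgroup. It does not depend on the element, since $H$ is connected.

\begin{lem}\label{lem:model}
\begin{enumerate}
\item If $(y,\eta)$ lies in the support of $\CC(\alpha_U)$, then the pullback of $\eta$ to $U$ vanishes along the closed orbit over $y$.
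\item For every real invariant function $h$ on $U$, we have $\varphi_{h+q}(\alpha_{U\times V})=\epsilon(V)\,\varphi_h(\alpha_U)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The covectors with the stated property form a closed set, since the Kempf-Ness set is proper over $U\git H$. Suppose $dh(y)$ lies outside this set. The critical locus of $h$ in $U$ is closed and invariant, so it misses the whole fibre over $y$. Thus $\varphi_h\mathcal P_U$ vanishes at $y$, and so does $\varphi_h(\alpha_U)$. These numbers determine the multiplicities of $\CC(\alpha_U)$.

(2) By the Thom-Sebastiani isomorphism on $U\times V$, the complex $\varphi_{h+q}\bQ[\dim V]$ is $\varphi_h\bQ$ tensored with the line $H_c^{\dim V}(V^{>0})$. The group $H$ acts trivially on this line, and $\sigma$ acts by $\epsilon(V)$. Now apply $\pi_*$, take perverse cohomology and use (V2).
\end{proof}

The closed set in (1) is the union of the conormal bundles of the Luna strata, so it has dimension $m$. We call $y\in Y$ a \emph{critical point} of $h$ if $dh$ vanishes along the closed orbit over $y$.

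\section{Real Critical Charts}\label{sec:chart}

Let $C$ be a smooth curve over $\bR$. Let $\mathcal W\to C$ be a polarized family of Calabi-Yau threefolds over $\bR$ with relative volume form $\kappa$. The stack of semistable sheaves with a given Hilbert polynomial is $\mM=[X/G]$, where $X$ is open in a Quot scheme and $G$ is a general linear group. The quotient $M=X\git G$ is projective over $C$ \cite[Chapter 4]{HL}. All of these are defined over $\bR$. A single threefold is the case of a constant family.

\subsection{Existence}
Let $Z$ be a scheme or analytic space over $C$, embedded with ideal $I$ in a space smooth over $C$. Let $\hat\Omega^\bullet$ be the relative de Rham complex completed along $Z$, and put
$$\mathsf F^2=[\,\hat I^2\to\hat I\hat\Omega^1\to\hat\Omega^2\to\cdots].$$
The cohomology of both complexes is functorial in $Z$ and independent of the embedding \cite{Har}.

The relative $(-1)$-shifted symplectic form of \cite{PTVV} assigns to a family of sheaves $\mathcal E$ over $Z$ a class $\fs\in H^1(\mathsf F^2)$. Here we use the comparison map from derived de Rham cohomology \cite{Bha}. The form is obtained by integrating $\kappa\wedge\ch_2$ over the threefold. So $\fs$ is real and additive under direct sums, and up to a fixed normalization its image in $H^1(\hat\Omega^\bullet)$ is
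\begin{equation}\label{eq:period}
\int_{\mathcal W/C}\kappa\wedge\ch_2(\mathcal E).
\end{equation}

Let $x\in M(\bR)$ correspond to a polystable sheaf $E$. Let $t$ be a real coordinate on a disc $\Delta\subset C$ around the image of $x$. Take a point of the closed orbit over $x$. Its stabilizer $\hat H$ in $G\rtimes\langle\sigma\rangle$ contains $H=\mathrm{Aut}(E)$ with index two. Averaging over a maximal compact subgroup of $\hat H$ in Luna's construction gives an $\hat H$-invariant slice $Z\subset X$.

\begin{defi}
A \emph{real chart} at $x$ consists of such a slice $Z$, an equivariant embedding $Z\subset U\times\Delta$ with $U$ a real model, and a real invariant holomorphic function $F$ on $U\times\Delta$. We require that the relative differential $dF$ cuts out $Z$ and represents $\fs$. The chart is \emph{minimal} if $\dim U=\dim\Ext^1(E,E)$.
\end{defi}

\begin{lem}
There is a minimal real chart at every $x\in M(\bR)$.
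\end{lem}

\begin{proof}
The space $\Ext^1(E,E)$ is a representation space of the Ext-quiver of $E$. Embed $Z$ equivariantly in $\Ext^1(E,E)\times\Delta$. Represent $\fs$ by a closed formal relative $1$-form $\omega\in\hat I\hat\Omega^1$. By reductivity we may take $\omega$ invariant and real.

The coefficients of $\omega$ generate $\hat I$. For one representative this is the nondegeneracy of the symplectic form \cite[\S7.2]{KLS}. It follows for every representative by Nakayama's lemma, since $dI$ vanishes at the origin by minimality.

We show that $\omega$ is exact near the origin. The relative de Rham cohomology of $\mathcal W|_\Delta$ has a basis of flat classes $\gamma_i\in H^3(\mathcal W|_\Delta,\bC)$. Write $[\kappa]=\sum a_i(t)\gamma_i$. Then \eqref{eq:period} equals $\sum a_i(t)\int\gamma_i\ch_2(\mathcal E)$. Each integral comes from the absolute completed de Rham cohomology of $Z$. This group is $H^1(Z,\bC)$ by \cite{Har}, and it vanishes on a contractible neighbourhood of the origin.

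So $\omega=d\hat F$ for a formal function $\hat F$, which we average to make it invariant and real. Take a real invariant holomorphic $F$ congruent to $\hat F$ modulo $\hat I^2$.
\end{proof}

\subsection{Comparison}
\begin{lem}\label{lem:moves}
Let $x'$ be a real point covered by a real chart. Near $x'$, this chart is related to any minimal real chart at $x'$ by isomorphisms and the following moves.
\begin{itemize}
\item[(M1)] Replace $U$ by a slice at the closed orbit over $x'$.
\item[(M2)] Replace $(U\times V,F+q)$ by $(U,F)$, with $(V,q)$ as in Lemma~\ref{lem:model}.
\item[(M3)] On a minimal chart, replace $F$ by another potential $F'$ for the same embedding.
\end{itemize}
In \emph{(M3)}, every convex combination of $F$ and $F'$ is a potential, and
\begin{equation}\label{eq:omega}
dF'-dF\equiv\textstyle\sum a_{ij}\,\partial_iF\;d(\partial_jF)\pmod{I^2}
\end{equation}
for some functions $a_{ij}$. On the fibre through $x'$, the two potentials differ by a constant and an equivariant automorphism isotopic to the identity and fixing $Z$.
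\end{lem}

\begin{proof}
Pass to a slice. The Morse lemma with parameters, applied equivariantly for a maximal compact subgroup, splits off the nondegenerate part of the Hessian. What remains is a minimal chart.

Two slices through a point are identified by a unique map $z\mapsto\exp(m(z))z$, where $m$ takes values in a fixed invariant complement of $\mathrm{Lie}(H)$. This map is equivariant and preserves $\fs$. It extends to an equivariant isomorphism of minimal embeddings. So only (M3) remains.

There $dF'-dF\in d(\hat I^2)$, which gives \eqref{eq:omega}. The Hessian vanishes at the origin, so all convex combinations $F_s$ have Jacobian ideal $I$. On the fibre through $x'$ we have $F'-F\in I^2$ up to a constant. Thus $F'-F=v_s(F_s)$ for vector fields $v_s$ with coefficients in $I$. Average them and integrate $-v_s$.
\end{proof}

Everything in this section applies to products of moduli stacks, with $\fs$ scaled by positive constants on the factors and with $\sigma$ allowed to exchange factors. Forgetting $\sigma$, it also applies at nonreal points.

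\section{Real BPS Invariants}\label{sec:inv}

\subsection{The weight function}
Let $K$ be the virtual canonical bundle of $\mM$ over $C$. Its fibre at $E$ is $\det R\Hom(E,E)$. On a chart, the cotangent complex is represented by
$$\mathfrak h\to T_U\to\Omega_U\to\mathfrak h^\vee,$$
with the Hessian in the middle. So $K=L^{\otimes2}$ on $Z_{\mathrm{red}}$, where $L=K_U\otimes\det\mathfrak h$. These are the identifications which define Joyce's canonical bundle; see \cite{Joy} and \cite[Theorem 3.18]{BBBBJ}. They are unchanged by (M1), and unchanged at the origin by (M3). Under (M2) they are related by the square of the volume form of $q$.

An antilinear automorphism $c$ of a complex line determines a real line, spanned by the vectors $v$ with $c(v)\in\bR_{>0}v$. An isomorphism $u\colon\sigma E\to E$ therefore determines a real line in $K_E$. A chart orients it by the squares of the corresponding vectors of $L$.

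The choices of $u$ form a torsor under the connected group $\mathrm{Aut}(E)$, and a chart orients all of these lines continuously. So the orientations define a local system $\fo$ on $M(\bR)$, and each chart gives a local generator $o(U,F)$.

Moves (M1) and (M3) preserve this generator. An antilinear element of the compact subgroup multiplies the volume form of $q$ by $\epsilon(V)$. Hence
\begin{equation}\label{eq:or}
o(U\times V,F+q)=\epsilon(V)\,o(U,F).
\end{equation}

\begin{prop-defi}\label{def:b}
The local expressions $\varphi_{F_t}(\alpha_U)\cdot o(U,F)$ agree on overlaps. They define a constructible $\fo$-valued function $b$ on each $M_t(\bR)$.
\end{prop-defi}

\begin{proof}
We check the moves of Lemma~\ref{lem:moves}. A slice changes neither $[U/H]$ nor $U\git H$ locally. For (M2), the signs in Lemma~\ref{lem:model}(2) and \eqref{eq:or} cancel. For (M3), use the last statement of Lemma~\ref{lem:moves}.
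\end{proof}

The sheaf $\varphi_{F_t}\mathcal P_U$ is the local model of the BPS sheaf \cite{DM,BDIKP}. By (V2), $b$ is the trace of $\sigma$ on its stalks. The Euler characteristics of the stalks define in the same way a function $\beta$ on $M_t(\bC)$. We put $\Omega=\int\beta\,d\chi$. For a generic polarization this is the usual BPS invariant.

The trace of an involution is congruent modulo $2$ to the dimension, and nonreal points come in pairs with equal $\beta$. At a rigid stable sheaf the minimal chart is a point, so $b=\pm1$. Once $\fo$ is trivialized, this proves Theorem~\ref{thm:A}(3).

\begin{exam}\label{ex:quat}
Consider the model for $E\oplus\sigma E$ with one arrow $v$, $w$ in each direction and $\sigma(v,w)=(\bar w,\bar v)$. Then $Y=\bR$ with coordinate $z=vw$, and $\alpha_U=-1$. Points with $z>0$ are real representations, and points with $z<0$ are quaternionic.

Take $F_t=tz+z^2$. For $t\neq0$ the stable point $z=-t/2$ has weight $1$, and the origin has weight $0$. For $t=0$ the origin has weight $1$. The stable point changes type as $t$ crosses $0$.
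\end{exam}

\subsection{Orientability}
\begin{thm}\label{thm:or}
Let $J\subset C(\bR)$ be an interval. Then $\fo$ is trivial on the part of $M(\bR)$ over $J$.
\end{thm}

\begin{proof}
Over $J$ the family is equivariantly diffeomorphic to a product with fibre $W$. Consider pairs consisting of a point of the Kempf-Ness set of $X$ and an antilinear unitary element fixing it. They map properly onto $M(\bR)$ with connected fibres. So, up to homotopy, every loop in $M(\bR)$ lifts to a loop of such pairs.

Let $T=S^1\times\bR/2\bZ$, with the free involution $(s,r)\mapsto(s,r+1)$. Take an equivariant locally free resolution of the universal sheaf, defined over $\bR$. Restrict it to the loop and form mapping tori in the $r$-direction. We obtain a class $\mathcal E$ in Atiyah's Real $K$-group $KR(W\times T)$.

For a Real line bundle on $T$, let $w\in\bZ/2$ be the number of orbits of zeros of a generic Real section. Suppose the bundle is the mapping torus of conjugation on $\ell\otimes\bC$, for a real line bundle $\ell$ on $S^1$. Then $w=w_1(\ell)$. To see this, use the section $a(s)+i\,a'(s)\sin\pi r$, with $a$ and $a'$ generic sections of $\ell$.

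For $V\in KR(W\times T)$, let $w(V)$ be this invariant for the determinant of the index of $\bar\partial+\bar\partial^*$ twisted by $V$. By Hodge theory, the monodromy of $\fo$ along the loop is $w(\mathcal E\otimes\mathcal E^\vee)$.

The map $w$ is additive and $w(1)=0$. Serre duality gives $w(V^\vee)=w(V)$, because $\kappa$ is real. So adding a trivial bundle to $\mathcal E$ does not change $w(\mathcal E\otimes\mathcal E^\vee)$, and we may assume that $\mathcal E$ is a Real bundle $V$ of rank $n$. In terms of formal roots $L_i$ of $V$, put
\begin{align*}
P&=\sum_{i<j}(L_i+L_i^{-1}-2)(L_j+L_j^{-1}-2)\\
&=V\otimes V^\vee+\Lambda^2V+\Lambda^2V^\vee-2(n-1)(V+V^\vee)+2n(n-1)-n.
\end{align*}
Then $w(V\otimes V^\vee)=w(P)$.

On a Grassmannian, $\ch(P)$ begins with $c_2^2-2c_1c_3+2c_4$. Hence $P$ is an integral combination of structure sheaves of Schubert varieties of codimension at least $4$. The terms of codimension $4$ add up to $c_2^2$ modulo $2$.

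The involution on the $8$-manifold $W\times T$ is free. So the equivariant classifying map of $V$ can be made transverse to all Schubert cells. It then misses those of codimension at least $5$, and meets those of codimension $4$ in finitely many orbits. Each orbit contributes to $P$, up to sign, the Bott class at a point plus its conjugate. The index of this class is the Bott class at a point of $T$ plus its conjugate, which has $w=1$. Therefore
$$w(P)=\int_{(W\times T)/\sigma}c_2(V)^2\pmod2,$$
where $c_2(V)$ is the equivariant Chern class reduced modulo $2$.

The quotient $(W\times T)/\sigma$ is $S^1\times W_\sigma$, where the $7$-manifold $W_\sigma$ is the mapping torus of $\sigma$. Write $c_2(V)=e+e'\theta$, with $e,e'$ pulled back from $W_\sigma$ and $\theta$ the generator of $H^1(S^1)$. Modulo $2$ its square is $e^2\in H^8(W_\sigma)=0$.
\end{proof}

\begin{defi}
Given a trivialization of $\fo$, the \emph{real BPS invariant} is $\Omega^\bR=\int_{M_t(\bR)}b\,d\chi$.
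\end{defi}

A trivialization may be changed independently on each connected component of the total space. So Theorem~\ref{thm:def} below also holds for each component separately, and in particular for each Chern character.

\section{Deformation Invariance}\label{sec:def}

Fix a trivialization of $\fo$ over $J$. We work near a point $t=0$ of $J$. Using real rational functions, embed the real moduli spaces by a map $(x,t)\colon M(\bR)\to\bR^N\times J$. On each chart, extend $x$ to a real invariant holomorphic map $\tilde x$ on $U\times\Delta$.

\subsection{Limits of critical points}
Let $(U,F)$ be a chart, let $n=\dim U$, and let $\varpi$ be the symplectic form of $T^*U$. Let $\fc_t\subset T^*U$ be the set of limits of sequences
$$\big(u_k,\;\lambda_k\,dF_{t_k}(u_k)\big),\qquad t_k\to t,\quad\lambda_k\in\bC,\quad\lambda_k\to\infty.$$
Put $\fc=\fc_0$. Let $\fc'\subset\fc$ be the union of two sets. The first consists of the limits with all $t_k=0$. The second consists of the limit points of $\fc_t$ as $t\to0$ with $t\neq0$.

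\begin{lem}\label{lem:rank}
The sets $\fc$ and $\fc'$ are analytic. We have $\varpi^2=0$ on $\fc$ and $\varpi=0$ on $\fc'$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the closure of $\{(u,\eta,t,\hbar):\hbar\eta=dF_t(u),\ \hbar\ne0\}$. It is analytic of dimension $n+2$. Its divisor $\hbar=0$ has fibres $\fc_t$. So $\dim\fc\le n+1$, and after shrinking $U$ we have $\dim\fc_t\le n$ for small $t\ne0$.

A limit of a one-parameter analytic family of Lagrangian subvarieties is Lagrangian. Every point of $\fc_t$ is reached by an arc in $\Gamma$ on which $\hbar$ is not identically zero. Taking the limit of the graphs of $dF_t/\hbar$ along this arc, we see that the point lies on a Lagrangian subvariety of $\fc_t$.

Components of dimension at most $n$ are therefore Lagrangian. At a smooth point of a component of dimension $n+1$, the tangent space contains an isotropic hyperplane, so $\varpi$ has rank at most $2$. Finally, both parts of $\fc'$ are limits of one-parameter families of Lagrangians.
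\end{proof}

Let $\Sigma\subset M_0(\bR)\times\bR^N$ be the set of $(x,\xi)$ such that $\xi\cdot d\tilde x(u)\in\fc$ for $u$ in the closed orbit over $x$. Define $\Sigma'$ in the same way from $\fc'$.

\begin{lem}\label{lem:sigma}
The sets $\Sigma$ and $\Sigma'$ do not depend on the chart or on $\tilde x$. They are closed and subanalytic, with $\dim\Sigma\le N+1$ and $\dim\Sigma'\le N$.
\end{lem}

\begin{proof}
Replacing $u_k$ by $u_k+a/\lambda_k$ shows that $\fc$ and $\fc'$ are invariant under translation by the image of the Hessian. Changing $\tilde x$ by an element of $I$ changes $d\tilde x(u)$ by an element of that image. By \eqref{eq:omega}, move (M3) changes limits of $\lambda_kdF$ by elements of that image too. Move (M2) multiplies the sets by $V^\vee$. Move (M1) has no effect, because $F$ and $\tilde x$ are invariant. This proves independence.

We may take $u$ in the Kempf-Ness set, so $\Sigma$ and $\Sigma'$ are closed and subanalytic. The set of pairs $(u,\xi)$ in the definition maps both to $\fc\subset T^*U$ and onto $\Sigma\subset T^*\bR^N$. The two canonical $1$-forms pull back to the same form $\xi\cdot dx$.

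A holomorphic form which vanishes on the smooth locus of an analytic set vanishes on every Whitney stratum. By Lemma~\ref{lem:rank}, the symplectic form of $T^*\bR^N$ therefore has rank at most $2$ on $\Sigma$ and rank $0$ on $\Sigma'$. The dimension bounds follow.
\end{proof}

Fix a general $\xi\in\bR^N$, and put $\rho=\xi\cdot\tilde x$ on each chart. The fibre $\Sigma_\xi\subset M_0(\bR)$ is a compact subanalytic set of dimension at most one. The fibre $\Sigma'_\xi$ is finite.

At a critical point of $F_t+\hbar\rho$ we have $d\rho=-dF_t/\hbar$. So, on compact subsets of a chart, the definitions give the following.
\begin{itemize}
\item[(L1)] For small $t$ and small $\hbar>0$, the critical points of $F_t+\hbar\rho$ are close to $\Sigma_\xi$.
\item[(L2)] Let $t_0$ be small, and let $\hbar$ be small depending on $t_0$. For $t=0$ and $t=t_0$, they are close to $\Sigma'_\xi$.
\end{itemize}
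By the proof of Lemma~\ref{lem:sigma}, both statements hold uniformly along linear homotopies between choices of $\tilde x$, and between potentials as in (M3).

\subsection{Conservation of the total weight}
\begin{thm}\label{thm:def}
The integer $\int_{M_t(\bR)}b\,d\chi$ is independent of $t\in J$.
\end{thm}

\begin{proof}
It suffices to compare $t=0$ with small $t=t_0$.

\emph{Step 1: cutting the graph.} Cover $M_0(\bR)$ by finitely many charts $(U_j,F_j)$. Choose a finite set $A\subset\Sigma_\xi\setminus\Sigma'_\xi$ such that the closure of each component of $\Sigma_\xi\setminus A$ lies in one chart. Around each $a\in A$ take a small closed ball $B_a\subset\bR^N$. We take these balls disjoint from each other and from $\Sigma'_\xi$. We also take them so small that the comparisons of Lemma~\ref{lem:moves} at $a$ hold over $B_a$, for all charts containing $a$.

On a neighbourhood $\mathcal N$ of $\Sigma_\xi$, choose a smooth partition of unity $\psi_j$ subordinate to the charts. We can arrange that each $\psi_j$ is locally $0$ or $1$ outside smaller concentric balls. Then $d\psi_j=\sum_a\eta_{ja}$, where $\eta_{ja}$ is a closed form supported in the interior of $B_a$, and $\sum_j\eta_{ja}=0$.

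Choose $t_0$ and then $\hbar$ as in (L1) and (L2). All critical points considered below then map into $\mathcal N$. Those with $t=0$ or $t=t_0$ map outside the balls $B_a$.

\emph{Step 2: local chains.} Intersect $\CC(\alpha_{U_j})\times[0,t_0]$ with the family of graphs of $d(F_{j,t}+\hbar\rho)$. Multiply by the sign comparing $o(U_j,F_j)$ with the fixed trivialization. This gives a relative Borel-Moore class $z_j$ of dimension one. By Lemma~\ref{lem:model}(1), it is supported on the critical points. Its boundary is $z_j(t_0)-z_j(0)$, where $z_j(t)$ is the intersection class in the fibre over $t$.

Pull back $\psi_j$ by $\tilde x$. It has compact support on the critical set, so Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\langle z_j(t_0),\psi_j\rangle-\langle z_j(0),\psi_j\rangle=\sum_a\langle z_j,\eta_{ja}\rangle.
\end{equation}

\emph{Step 3: flux does not depend on the chart.} Let $\eta$ be a closed $1$-form on $\mathcal N$ supported in the interior of $B_a$. We show that $\langle z_j,\eta\rangle$ is the same for all charts containing $a$. Move (M1) changes nothing near $a$.

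A linear homotopy of $\tilde x$, or of the potential in (M3), gives a class of dimension two over $[0,t_0]\times[0,1]$. The faces $t=0$ and $t=t_0$ miss the support of $\eta$. Since $\eta$ is closed, the other two faces have equal pairing with it.

For (M2), we may therefore assume that $\rho$ is pulled back from $U$. Add a small general linear function on $Y\subset\bR^m$. This is another homotopy, so it does not change the pairings. The conormal bundles of the Luna strata have dimension $m$. So the critical set is now a curve with finite fibres over $[0,t_0]$, and it is the same for $U$ and $U\times V$. Each of the two classes is determined by its multiplicities at general points of this curve. By (V3), Lemma~\ref{lem:model}(2) and \eqref{eq:or}, the multiplicities agree.

Summing \eqref{eq:stokes} over $j$ and using $\sum_j\eta_{ja}=0$, we get
$$\sum_j\langle z_j(t_0),\psi_j\rangle=\sum_j\langle z_j(0),\psi_j\rangle.$$

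\emph{Step 4: the two ends.} Let $t$ be $0$ or $t_0$. The class $z_j(t)$ is the intersection of the graph of $d\rho$ with the translate of $\CC(\alpha_{U_j})$ by $-dF_{j,t}/\hbar$, taken with the sign of Step 2. By Lemma~\ref{lem:limit}, these signed translates tend to $\CC(b)$ as $\hbar\to0$.

By Lemma~\ref{lem:model}(1), the limit meets the graph of $d\rho$ only at points where $d\rho\in\fc_t$. Such points are close to $\Sigma'_\xi$, where each $\psi_j$ is locally $0$ or $1$. So for small $\hbar$, fact (V3) gives
$$\sum_j\langle z_j(t),\psi_j\rangle=\sum_j\int_{\{\psi_j=1\}}\varphi_\rho(b)\,d\chi=\int_{M_t(\bR)}\varphi_\rho(b)\,d\chi=\int_{M_t(\bR)}b\,d\chi.$$
The last equality uses the compactness of $M_t(\bR)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}.

\section{Wall-Crossing}\label{sec:wc}

\subsection{Statement}
Fix $W$. Let $\mathcal A$ be the abelian category of Gieseker semistable sheaves with a fixed reduced Hilbert polynomial. We now write $M=\coprod_\gamma M_\gamma$ for the union of its moduli spaces, indexed by Chern characters. It is a monoid under direct sum.

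A \emph{slope function} is a quotient $\mu=\theta/r$, where $r$ is the multiplicity and $\theta$ is a real linear function of the Chern character. It is \emph{real} if $\mu(\sigma E)=\mu(E)$. It is \emph{generic} if $\mu(E)=\mu(F)$ implies $\chi(E,F)=0$.

The $\mu$-semistable objects have a moduli space $M^\mu$, proper over $M$. Over a chart it is obtained from King's semistable locus in $U$ \cite{Tod}. Taking slices there, Proposition-Definition~\ref{def:b} gives functions $b^\mu$ on $M^\mu(\bR)$ and $\beta^\mu$ on $M^\mu(\bC)$. The local system for $b^\mu$ is pulled back from $M(\bR)$.

For $x\in M(\bR)$, let $o_x\in\fo_x$ be the generator given by a minimal chart at $x$. It is not continuous in $x$. For $x,x'\in M(\bR)$ and $z\in M(\bC)$, put
\begin{equation}\label{eq:prod}
o_x\cdot o_{x'}=(-1)^{\langle x',x\rangle}o_{x\oplus x'},\qquad N(z)=(-1)^{\langle z,z\rangle}o_{z\oplus\sigma z}.
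\end{equation}

\begin{lem}\label{lem:cont}
The first formula defines an isomorphism of local systems $\fo\boxtimes\fo\cong\oplus^*\fo$. The second defines a continuous section over $M(\bC)$.
\end{lem}

\begin{proof}
Take a minimal chart $U$ at $x\oplus x'$, and let $\bC^*$ scale the first summand. The fixed locus is a minimal chart for the product at $(x,x')$. At a nearby point $y\oplus y'$, write the space split off by (M2) as $V=V_-\oplus V_0\oplus V_+$ according to weight. The space split off from the fixed locus is $V_0$.

The form pairs $V_+$ with $V_-$. So a positive subspace of $V_+\oplus V_-$ is isomorphic to $V_+$, on which $\sigma$ acts antilinearly. Thus $\epsilon(V)=(-1)^{\dim V_+}\epsilon(V_0)$. Since $\dim V_+=\langle y',y\rangle-\langle x',x\rangle$, the first claim follows from \eqref{eq:or}.

Now take $y\oplus\sigma y$ near $z\oplus\sigma z$. Here $\sigma$ exchanges $V_+$ and $V_-$. It acts complex linearly on their positive subspace, which therefore contributes no sign. It also exchanges the two halves of $V_0$, each of dimension $\langle y,y\rangle-\langle z,z\rangle$. So $\epsilon(V)=(-1)^{\langle y,y\rangle-\langle z,z\rangle}$, which proves the second claim.
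\end{proof}

So $\mathsf A=\prod_\gamma H_0(M_\gamma(\bR);\fo\otimes\bQ)$ is an associative algebra. Elements of degrees $\gamma,\delta$ commute up to $(-1)^{\chi(\gamma,\delta)}$. Deform the product by
$$v*v'=e^{-\hbar\chi(\gamma,\delta)}\,v\cdot v'.$$
Let $\mathsf Z\subset\mathsf A$ be the part in degrees of the form $\delta+\sigma\delta$. For $\sigma$-invariant $\gamma$ we have $\chi(\gamma,\delta+\sigma\delta)=2\chi(\gamma,\delta)$. So $\mathsf Z$ is central at $\hbar=0$, and the $*$-commutator makes
$$\mathfrak L=\big(\hbar^{-1}\mathsf Z+\mathsf A[[\hbar]]\big)\big/\hbar\,\mathsf A[[\hbar]]$$
a Lie algebra. Its part of nonzero degree is pronilpotent.

By Theorem~\ref{thm:or}, each component $a$ of $M(\bR)$ has a generator $x_a\in\mathsf A$, unique up to sign. Write $\Omega^{\bR,\mu}_ax_a$ for the integral of $b^\mu$ over the preimage of $a$. For a component $c$ of $M(\bC)$, let $N_c\in\mathsf Z$ be the class of $N(z)$ for $z\in c$. Let $\Omega_c^\mu$ be the integral of $\beta^\mu$ over the preimage of $c$. Put
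$$\Phi^\mu_s=\frac1{8\hbar}\sum_{\mu(c)=s}\Omega^\mu_c\sum_{m\ge1}\frac{N_c^m}{m^2}-\frac12\sum_{\mu(a)=s}\Omega_a^{\bR,\mu}\sum_{k\text{ odd}}\frac{x_a^k}{k}\ \in\mathfrak L.$$
This does not depend on the signs chosen for the $x_a$.

\begin{thm}\label{thm:wc}
In $\exp\mathfrak L$, the product $\prod_s\exp\Phi^\mu_s$, taken in order of decreasing $s$, is the same for all generic real slope functions $\mu$.
\end{thm}

Ordered factorizations are unique. So the real and complex invariants for one $\mu$ determine those for every other.

\subsection{Quivers without potential}
Let $Q$ be the Ext-quiver of a real point of $M$. Its Euler form is $\langle\ ,\ \rangle$, and $\sigma$ acts antilinearly on its category of representations. Let $\mathfrak R_d$ be the stack of representations of dimension $d$, and let $\pi\colon\mathfrak R_d\to R_d$ be the map to the affine quotient.

We use two theorems of Davison-Meinhardt \cite[Theorems A, B and C]{DM} with zero potential; the second refines \cite{MR}.
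\begin{itemize}
\item[(Q1)] After applying $\pi_*$, the Gysin sequences of the Harder-Narasimhan stratification of $\mathfrak R_d$ break into short exact sequences of perverse cohomology sheaves.
\item[(Q2)] Let $\mu$ be generic and fix a slope. Over the semistable moduli spaces, the total perverse cohomology of the direct images of $\bQ$ is a free commutative algebra under the Hall product. Commutativity is twisted by the sign $(-1)^{\langle d,e\rangle}$. Up to shift, the generators are $\mathcal P^\mu_d\otimes\bQ[u]$. Here $u=c_1(\det)$, and $\mathcal P^\mu_d$ is the intersection complex if there are stable points and zero otherwise.
\end{itemize}
The maps in these statements are built from pullbacks, Gysin maps and multiplication by $u$. They commute with $\sigma$ once Tate twists are recorded, and $\sigma$ acts on $\bQ(-1)$ by $-1$.

Let $b_d$ and $\beta_d$ be the trace function and the Euler characteristic function of the direct image of $\mathcal P_d^\mu$ on $R_d$. Let $\delta_z$ be the characteristic function of a point $z\in R_d$. As in \eqref{eq:prod}, multiply functions of degrees $d,e$ by convolution with the sign $(-1)^{\langle e,d\rangle}$, and put $N(z)=(-1)^{\langle d,d\rangle}\delta_{z\oplus\sigma z}$. Define $*$ and $\mathfrak L$ as before.

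\begin{prop}\label{prop:quiver}
The ordered product of the exponentials of the elements
$$\sum_{\mu(d)=s}\Big(\frac1{8\hbar}\sum_{m\ge1}\frac1{m^2}\int_{R_d(\bC)}\beta_d(z)N(z)^m\,d\chi-\frac12\sum_{k\text{ odd}}\frac1k\int_{R_d(\bR)}b_d(z)\,\delta_z^k\,d\chi\Big)$$
is independent of the generic real slope function $\mu$.
\end{prop}

\begin{proof}
For a complex $\mathcal K$ on $R_d$ with an action of $\sigma$, put $[\mathcal K]=\sum_i(-y)^i\tr\pH^i\mathcal K$. Put
$$S=\sum_d\big[\pi_*\bQ_{\mathfrak R_d}[-\langle d,d\rangle]\big].$$
Define $S_s^\mu$ in the same way from the semistable stacks of slope $s$.

The Harder-Narasimhan stratum of type $(d_1,\dots,d_l)$ has codimension $c=-\sum_{i<j}\langle d_i,d_j\rangle$. Its Gysin map contributes the factor $(-y^2)^c$. Only $\sigma$-invariant types contribute to the trace. Including the shifts, each pair $i<j$ contributes
$$(-y)^{\langle d_i,d_j\rangle+\langle d_j,d_i\rangle}(-y^2)^{-\langle d_i,d_j\rangle}=(-1)^{\langle d_j,d_i\rangle}y^{-\chi(d_i,d_j)}.$$
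So, with $y=e^\hbar$, statement (Q1) says that $S$ is the ordered $*$-product of the $S_s^\mu$.

We compute $S^\mu_s$ from (Q2), pushed forward to the affine quotients by the decomposition theorem. Let $b_d(y)$ and $\beta_d(y)$ be the refinements of $b_d$ and $\beta_d$ by perverse degree. The logarithm of the trace of $\sigma$ on a free commutative algebra is a sum over $k\ge1$. Its $k$-th term is $1/k$ times the trace of $\sigma$ composed with a $k$-cycle, acting on the $k$-th tensor power of the generators. The fixed tuples are $(z,\sigma z,z,\dots)$, where $z$ is real for odd $k$ and arbitrary for even $k$.

We determine the signs. Put $p=\langle d,d\rangle$ and $p'=\langle d,\sigma d\rangle$. For odd $k$, the commutativity twist and the shift each give $(-1)^{(k-1)p}=1$. The Tate twists give the sign in $\delta_z^k$. For $k=2m$, the commutativity twist gives $(-1)^{(m-1)p+mp'}$, the shift gives $(-1)^p$, and the Tate twists give $(-1)^{mp'}$. The product is $(-1)^{mp}$, which is the sign in $N(z)^m$.

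Since $\sigma(u)=-u$, we obtain
\begin{align*}
\log S_s^\mu=&-\sum_d\sum_{k\text{ odd}}\frac{\int b_d(y^k)(z)\,\delta_z^k\,d\chi}{k\,(y^{-k}+y^k)}\\
&-\sum_d\sum_{m\ge1}\frac{\int\beta_d(y^{2m})(z)\,N(z)^m\,d\chi}{2m\,(y^{-2m}-y^{2m})}.
\end{align*}
By Verdier duality $\beta_d(y)=\beta_d(y^{-1})$, so $\beta_d(e^\hbar)=\beta_d+O(\hbar^2)$. Modulo $\hbar$, the right side is therefore the element in the statement. Finally, $S$ does not depend on $\mu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wc}}
Take a minimal chart $(U,f)$ at $x\in M(\bR)$. Take logarithms in Proposition~\ref{prop:quiver}, and compare the coefficients of $\hbar^{-1}$ and $\hbar^0$ in the dimension vector of $x$. We get identities between functions on $Y$.

Each side is a linear combination of products of the integrals in the proposition. The coefficients come from the Baker-Campbell-Hausdorff formula and depend only on Chern characters. Up to the signs of \eqref{eq:prod}, each product is the proper pushforward of an external product of functions on semistable moduli spaces, along a map
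$$(z_i,w_j)\longmapsto\bigoplus_iz_i^{\oplus k_i}\oplus\bigoplus_j(w_j\oplus\sigma w_j)^{\oplus m_j}.$$
Here the $z_i$ are real points and the $w_j$ are complex points.

Apply $\varphi_f$ and evaluate at the origin. By (V1), we may apply it before pushing forward. The corresponding product of representation spaces is the fixed locus in $U$ of a reductive subgroup. Hence the restriction of $f$ to it is a minimal potential for the product of the moduli stacks. By additivity, the class $\fs$ is scaled by $k_i$ or $m_j$ on the factors.

By Lemma~\ref{lem:moves}, we may replace this potential by the corresponding sum of potentials $f_i$, $f'_j$ of the factors. On real points this sum is $\sum k_if_i+\sum2m_j\re f'_j$. Positive multiples do not affect vanishing cycles. The operator $\varphi_{\re f'_j}$ computes Euler characteristics of complex vanishing cycles. By \eqref{eq:TS}, the result is the same product formed with $b^\mu$ and $\beta^\mu$, evaluated at $x$ in the basis $o_x$.

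So the identities hold for $\fo$-valued constructible functions on $M(\bR)$. By Lemma~\ref{lem:cont}, Euler integration is an algebra homomorphism from these functions to $\mathsf A$. Applying it proves the theorem. \qed

\begin{exam}
We record the two simplest jumps. Let $a,a'$ be real components of classes $\gamma,\gamma'$. The commutator of their linear terms changes the invariant of $x_ax_{a'}$ by $\pm\Omega_a^\bR\Omega_{a'}^\bR$ if $\chi(\gamma,\gamma')$ is odd, and by zero if it is even. This agrees with the Euler characteristic of a real projective space of extensions.

Now let $c\neq\sigma c$ be a complex component of class $\delta$. The commutator changes the invariant of $N_cx_a$ by $\pm\chi(\delta,\gamma)\,\Omega_c\,\Omega^\bR_a$. Here the extensions form a product of two complex projective spaces exchanged by $\sigma$, whose real locus is one complex projective space.
\end{exam}

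\end{document}
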